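\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{notation}[definition]{Notation}
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\cG}{\mathbb{G}}
\newcommand{\cGh}{\widehat{\mathbb{G}}}
\newcommand{\cK}{\mathbb{K}}
\newcommand{\ot}{\otimes}
\newcommand{\deh}{\hat{\Delta}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\Lbar}{\overline{\Lambda}_+}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\xo}{\xi^\circ}
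\newcommand{\muh}{\widehat{\mu}}
\newcommand{\At}{\widetilde{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ZM}{Z_{\mathrm{M}}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cst}{C$^*$}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Irred}{Irred}

\begin{document}

\begin{center}
{\LARGE\bf Martin boundaries of the duals of $q$-deformed \vspace{2mm}\\
Lie groups and of orthogonal quantum groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

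\begin{abstract}
\noindent We identify the Martin boundary of the dual of $G_q$, and of every monoidally equivalent quantum group, for all simply connected semisimple
compact Lie groups $G$ and $0<q<1$. For random walks satisfying the Ney--Spitzer condition, in particular for finitely supported ones, it is a
continuous field of quantum homogeneous spaces induced from Levi subgroups. For the orthogonal quantum groups $A_o(F)$, we compute the Martin boundary
without any moment assumption. It is a higher dimensional Podle\'s sphere as soon as the $x/\log x$ moment is finite, and this moment condition is
optimal.
\end{abstract}

\section*{Introduction}

Izumi \cite{iz} associated a Poisson boundary with an invariant random walk on a discrete quantum group, and Neshveyev and Tuset \cite{NT} a Martin
boundary. The first is well understood for the duals of $q$-deformations $G_q$: it is the quantum flag manifold $T\backslash G_q$, by
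\cite{iz,INT,To}. Much less is known about the second.

For the dual of $\SU_q(2)$ the Martin boundary is the Podle\'s sphere \cite{NT}. Vaes and Vander Vennet \cite{VVV}, using \cite{VV}, identified it for
the dual of $A_o(F)$ with a higher dimensional Podle\'s sphere, provided that the walk has a finite first moment. De Rijdt and Vander Vennet
\cite{DRVV} then showed how boundaries are transported along a monoidal equivalence, Jordans \cite{Jo} gave a categorical formulation, and Malacarne
and Neshveyev \cite{MN} treated finitely supported walks on the dual of $A_u(F)$. The case of $\SU_q(n)$, $n\geq 3$, is pointed out as open in
\cite{VVV} and has, to our knowledge, remained so. For $q=1$, there are partial results of Biane \cite{Bi} and Collins \cite{Co}.

In Theorem \ref{thm.main}, we identify the Martin boundary of the dual of every compact quantum group that is monoidally equivalent to some $G_q$. The
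theorem applies to all generating measures satisfying the exponential moment condition of Ney and Spitzer \cite{NS}. As soon as the rank is at least
two, the answer differs from the flag manifold. It is a continuous field over a boundary of the Weyl chamber, which records both a direction and the
distances to the walls, and its fibres are induced from matrix algebras over quantum Levi subgroups. This is the quantum counterpart of the results of
Guivarc'h, Ji and Taylor \cite{GJT} on symmetric spaces and of R\'emy and Trojan \cite{RT} on affine buildings.

In Theorem \ref{thm.rankone}, we return to $A_o(F)$ and compute the Martin boundary for \emph{every} generating measure $\mu$, in terms of the ratio
limits of a classical Green function. We deduce that the identification of \cite{VVV} holds whenever $\sum_x \mu(x)\, x/\log (x+2)<\infty$. Theorem
\ref{thm.sharp} shows that $x/\log x$ cannot be replaced by any function of smaller order, and that in higher rank no subexponential moment suffices.
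In rank at least two and without the Ney--Spitzer condition, we only obtain an embedding of the Martin boundary (Proposition \ref{prop.general}) and we
do not determine its image.

The main step of our method is to show that, for large $\lam$, the top Levi components in $V\ot V_\lam$ lie close to $V\ot V_\lam^\tp$. Asymptotics of
this type along a ray $\N\lam$ were conjectured by Bhattacharjee, Giselsson and Neshveyev \cite{BGN}. They verified them for $\SU(n)$ with $\lam$ regular
or a multiple of $\om_1$, and used them to obtain flag manifolds as limits of matrix algebras. We prove what we need for all $G$ by a computation with
quantum traces. Subalgebras are handled through their module categories, as in \cite{DCY,Jo,MN}. The Green function is estimated by the exponential
change of measure of \cite{NS}, together with an argument that gives uniformity up to the walls. In rank one, the ratio limit is obtained by counting
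steps of a given size, a device going back to Chung and Erd\H{o}s \cite{CE}. The analogous classical problem for isotropic walks on trees was studied by
Cartwright and Sawyer \cite{CS}, and lacunary measures were used to produce pathological Martin boundaries of groups by Gou\"ezel \cite{Go}.

\section{Preliminaries}

Tensor products of \cst-algebras are minimal and we use leg numbering. Representations are unitary and finite dimensional, and $\Hom(V,V')$ is the space
of intertwiners from $V$ to $V'$. The \emph{entries} of $T\in\B(H,H')\ot A$ are its slices $(\om\ot\id)(T)\in A$.

\subsection*{Compact and discrete quantum groups}

We follow the conventions of \cite{VVV}. For a compact quantum group $\cG$, we have $\ell^\infty(\cGh)=\prod_{x\in\Irred(\cG)}\B(H_x)$, with its ideals
$c_c(\cGh)\subset c_0(\cGh)$ and comultiplication $\deh$. The components of $a \in \ell^\infty(\cGh)$ are written $a_x$. Every representation $V$
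carries a canonical positive operator $Q_V$, with $Q_{V\ot V'}=Q_V\ot Q_{V'}$. We put $\tr_V=\Tr(Q_V^{-1}\,\cdot\,)$, so that $d(V)=\tr_V(1)$ is the
quantum dimension. For a suitable $t\in\Hom(\C,\overline V\ot V)$,
\begin{equation}\label{eq.partial}
(\tr_V\ot\id)(T)=(t^*\ot1)(1\ot T)(t\ot 1)\;.
\end{equation}
So $\tr_V\ot\id$ maps intertwiners to intertwiners. For irreducible $x,y$, the projection $p^{V\ot x}_y$ onto the $y$-isotypic component of $V\ot x$
therefore satisfies
\begin{equation}\label{eq.trace}
(\tr_V\ot\id)(p^{V\ot x}_y)=\mult(y,V\ot x)\,\frac{d(y)}{d(x)}\,1\;.
\end{equation}

\subsection*{$q$-deformations and their Levi subgroups}

Fix $q=e^{-\hbar}\in\,]0,1[$ and a simply connected semisimple compact Lie group $G$ of rank $r$. Throughout, $\cK$ denotes $G_q$. When $G=\SU(2)$, we
also allow $\cK=\SU_{-q}(2)$.

Let $\Lam$ be the weight lattice, $\fa=\Lam\ot\R$ and $\cW$ the Weyl group. Short roots satisfy $(\al,\al)=2$. We write $R_+$ for the positive roots,
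$\rho$ for their half sum, $\al_i$ for the simple roots and $\lam=\sum_i\lam_i\om_i$ for the expansion in fundamental weights. Thus the set $\Lam_+$ of
dominant weights is $\N^r$. We write $\nu<\nu'$ if $\nu'-\nu$ is a non-empty sum of simple roots. For $I\subset\{1,\ldots,r\}$, let $R_+^I$ be the set
of positive roots in the span of $(\al_i)_{i\in I}$ and $\rho_I$ their half sum. Put
$$\Lam_+^I=\{\nu\in\Lam\mid \nu_i\geq0\text{ for }i\in I\}\quad\text{and}\quad \ell(\be)=2(\rho-\rho_I,\be)\;.$$
Then $\ell(\al_i)=0$ for $i\in I$ and $\ell(\al_j)\geq2$ for $j\notin I$.

We use the following standard facts, see \cite{NTbook,NTlevi}.
\begin{itemize}
\item The quantum group $\cK$ is co-amenable. For every $I$, it has a closed quantum subgroup $L=L_I$ containing the maximal torus $T=L_\emptyset$.
\item The irreducible representations $V_\lam$ of $\cK$ and $W^I_\nu$ of $L_I$ are labeled by $\lam\in\Lam_+$ and $\nu\in\Lam_+^I$. Their weight
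multiplicities, and hence the fusion and branching rules, are the classical ones.
\item The operator $Q_V^{-1}$ acts on vectors of weight $\be$ by $q^{-2(\rho,\be)}$. In short, $Q_V^{-1}=q^{-2(\rho,\wt)}$.
\end{itemize}
The sign in the last formula depends on conventions. We obtain it by replacing $R_+$ with $-R_+$ if necessary, which does not change the subgroups $L_I$.

Fix $I$. The weight spaces of $V_\lam$ with $\ell(\be)=\ell(\lam)$ span an $L$-subrepresentation $V_\lam^\tp\cong W^I_\lam$. We denote the projection
onto it by $t_\lam$. For any representation $M$ of $\cK$, let $M^\tp$ be the sum of the top components of its irreducible subrepresentations. Since the
$W^I_\lam$ are mutually inequivalent, restriction is a bijection
\begin{equation}\label{eq.top}
\Hom_\cK(M,M')\to\Hom_L(M^\tp,{M'}^\tp)\;.
\end{equation}
Let $d_I(\nu)\geq 1$ be the trace of $q^{-2(\rho_I,\wt)}$ on $W^I_\nu$. Weyl's formula gives
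\begin{gather}
d_I(\nu)=\prod_{\al\in R_+^I}\frac{\sinh\hbar(\nu+\rho,\al)}{\sinh\hbar(\rho,\al)}\;,\notag\\
\kappa(\lam):=\frac{\tr_{V_\lam}(t_\lam)}{d(\lam)}=\frac{q^{-\ell(\lam)}d_I(\lam)}{d(\lam)}
=\prod_{\al\in R_+\setminus R_+^I}\frac{1-q^{2(\rho,\al)}}{1-q^{2(\lam+\rho,\al)}}\;.\label{eq.kappa}
\end{gather}

\begin{notation}\label{not.xi}
Put $\Lbar=(\N\cup\{\infty\})^r$. Whenever $\xi\in\Lbar$ is given, we set
$$I=\{i\mid\xi_i<\infty\}\;,\quad L=L_I\;,\quad \xo=\sum_{i\in I}\xi_i\om_i\;,\quad W_\xi=W^I_{\xo}\;.$$
If $\lam\in\Lam_+$ is close to $\xi$, then $\lam_i=\xi_i$ for $i\in I$. So $V_\lam^\tp\cong W_\xi\ot\chi$, where $\chi=W^I_{\lam-\xo}$ is one-dimensional.
This yields an isometry $v_\lam:W_\xi\to V_\lam$, unique up to a phase, with $v_\lam v_\lam^*=t_\lam$. In any representation of $L$, we denote by $e_\nu$
the isotypic projection of type $W^I_\nu$, with $e_\nu=0$ if $\nu\notin\Lam^I_+$. For a function $f$ on $\Lam_+^I$, we put
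$f^V=\sum_\nu f(\nu)e_\nu\in\End_L(V\ot W_\xi)$.
\end{notation}

For fixed $V$ and $\lam$ close enough to $\xi$, we have
\begin{equation}\label{eq.stable}
(V\ot V_\lam)^\tp\cong V\ot V_\lam^\tp\quad\text{as representations of } L\;.
\end{equation}
Indeed, on both sides only weights $\nu=\lam+\be\in\Lam^I_+$ occur, with $\be$ a weight of $V$, and these are dominant. By the Brauer--Klimyk formula, the
multiplicities are $\sum_w\det(w)\dim V(w(\nu+\rho)-\lam-\rho)$, where $V(\be)$ denotes a weight space and $w$ runs through $\cW$, resp.\ the Weyl group
$\cW_I$ of $L$. The terms with $w\notin\cW_I$ eventually vanish, because $|w\lam-\lam|\to\infty$.

\section{The Martin boundary of a discrete quantum group}

From now on, $\cG$ is a compact quantum group monoidally equivalent to $\cK$. So $\Irred(\cG)=\Lam_+$, with the fusion rules and quantum dimensions of
$\cK$. We write $H_V$ for the space of the representation of $\cG$ corresponding to $V$.

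Let $\mu$ be a probability measure on $\Lam_+$. Put $\psi_\lam=\Tr(Q_\lam\,\cdot\,)/d(\lam)$ and $P_\mu=\sum_\lam\mu(\lam)(\id\ot\psi_\lam)\deh$. These
Markov operators compose according to the convolution
$$(\delta_\nu*\delta_\eta)(\lam)=\mult(\lam,\nu\ot\eta)\frac{d(\lam)}{d(\nu)d(\eta)}\;.$$
We always assume that $\mu$ is \emph{generating}, meaning that $\gamma:=\sum_{n\geq0}\mu^{*n}$ is everywhere positive. With $\chi_\lam$ the classical
character, define
$$\muh(s)=\sum_\lam\mu(\lam)\frac{\chi_\lam(e^s)}{d(\lam)}=\sum_{\be\in\Lam}c_\be\, e^{(s,\be)}\in\,]0,\infty]\quad\text{for } s\in\fa\;.$$
This transform turns convolution into multiplication. The family $(c_\be)$ is non-negative and $\cW$-invariant, and its support generates $\Lam$. We have
$\muh(2\hbar\rho)=1$ and $\muh(0)<1$. Since $\mult(\lam,\nu\ot\eta)\leq\dim V_\eta$,
\begin{equation}\label{eq.apriori}
(\delta_\nu*\mu^{*n})(\lam)\leq\frac{d(\lam)}{d(\nu)}\,\muh(0)^n\;.
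\end{equation}
So the walk is transient, as observed in \cite{NT}. Moreover, $\gamma(\lam)\leq\sum_n(\delta_\lam*\mu^{*n})(\lam)\leq(1-\muh(0))^{-1}$, so that $\gamma$ is
bounded.

Let $\overline\mu(\lam)=\mu(\overline\lam)$ and $\Gamma=\sum_nP_{\overline\mu}^n$. Let $p_0\in c_c(\cGh)$ be the support of the co-unit. Then
$g:=\Gamma(p_0)$ is the central function
$$g(\lam)=\gamma(\lam)/d(\lam)^2\;.$$

\begin{definition}[Defs.\ 3.1 and 3.2 in \cite{NT}]
The \emph{Martin compactification} $\At_\mu\subset\ell^\infty(\cGh)$ is the \cst-algebra generated by $c_0(\cGh)$ and the elements $\Gamma(a)g^{-1}$,
$a\in c_c(\cGh)$. The \emph{Martin boundary} is $A_\mu=\At_\mu/c_0(\cGh)$.
\end{definition}

By \cite[Section 3]{NT}, the elements $\Gamma(a)g^{-1}$ are indeed bounded, and the adjoint action and $\deh$ induce actions of $\cG$ and $\cGh$ on $\At_\mu$
and $A_\mu$.

For $\be\in\Lam$, put $r_\be(\lam)=g(\lam+\be)/g(\lam)$ and
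$$p^V_\be=\bigl(p^{V\ot\lam}_{\lam+\be}\bigr)_{\lam\in\Lam_+}\in\B(H_V)\ot\ell^\infty(\cGh)\;,$$
both being $0$ at those $\lam$ for which $\lam+\be\notin\Lam_+$.

\begin{lemma}\label{lem.kernel}
The \cst-algebra $\At_\mu$ is generated by $c_0(\cGh)$ and the entries of the elements $k^V=\sum_\be p_\be^V(1\ot r_\be)$. Every $r_\be$ is bounded.
\end{lemma}
\begin{proof}
By co-associativity, $\deh(g)=(\id\ot\Gamma)\deh(p_0)$. The entries of the component of $\deh(p_0)$ in $\B(H_\lam)\ot\ell^\infty(\cGh)$ fill
$\B(H_{\overline\lam})$. The component of $\deh(g)(1\ot g^{-1})$ in $\B(H_V)\ot\ell^\infty(\cGh)$ is $k^V$. This proves the first statement. For the
second, write $\be=\be_+-\be_-$ with $\be_\pm\in\Lam_+$ and take $V=\overline{V}_{\be_-}\ot V_{\be_+}$. If $\lam+\be$ is dominant, it occurs in
$V\ot V_\lam$, so that $r_\be\leq\|k^V\|$.
\end{proof}

\section{Monoidal equivalence}

By Theorem 3.9 and Proposition 3.13 of \cite{BDRV}, the monoidal equivalence is implemented by a unital \cst-algebra $B$ with a faithful state $\om$ and
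unitaries $X^V\in\B(H_V,V)\ot B$ having the following properties. We abbreviate $X^\lam=X^{V_\lam}$.
\begin{itemize}
\item The entries of the $X^V$ span a dense subspace of $B$, and $X^{V\ot V'}=X^V_{13}X^{V'}_{23}$.
\item If $S\in\Hom_\cK(V,V')$, then $(X^{V'})^*(S\ot1)X^V=S'\ot1$, where $S'$ is the corresponding intertwiner for $\cG$.
\item There are commuting ergodic actions $\delta:B\to C(\cK)\ot B$ and $\be_\cG:B\to B\ot C(\cG)$. They multiply $X^V$ on the left, resp.\ on the right,
by the corresponding representation.
\item For $a\in\B(V_\lam)$, the orthogonality relations read
\begin{equation}\label{eq.orth}
(\id\ot\om)\bigl((X^\lam)^*(a\ot1)X^\lam\bigr)=\frac{\tr_{V_\lam}(a)}{d(\lam)}\,1\;.
\end{equation}
\end{itemize}
If $\cG=\cK$, one takes $B=C(\cK)$, and $X^V$ is the representation $V$ itself. In general,
$$\theta_\lam:\ell^\infty(\cGh)\to\B(V_\lam)\ot B:\theta_\lam(a)=X^\lam(a_\lam\ot1)(X^\lam)^*$$
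is a $^*$-homomorphism that intertwines the adjoint action with $\id\ot\be_\cG$.

\begin{definition}
Let $\xi\in\Lbar$. Denote by $U\in\B(W_\xi)\ot C(L)$ the representation $W_\xi$ and by $\delta_L$ the restriction of $\delta$ to $L$. Put
$$B_\xi=\{b\in\B(W_\xi)\ot B\mid(\id\ot\delta_L)(b)=U_{12}b_{13}U_{12}^*\}\;.$$
For $T\in\Hom_L(V\ot W_\xi,V'\ot W_\xi)$, put $\la T\ra=(X^{V'}_{13})^*\,T_{12}\,X^V_{13}$.
\end{definition}

The action $\id\ot\be_\cG$ on $B_\xi$ is ergodic. For $\xi=(\infty,\ldots,\infty)$ we get the algebra $T\backslash B$ of $T$-invariant elements, which is
the quantum flag manifold when $\cG=G_q$.

\begin{lemma}\label{lem.span}
The entries of $\la T\ra$ belong to $B_\xi$. Those with $V'=\C$ span a dense subspace of $B_\xi$.
\end{lemma}
\begin{proof}
The first statement is a reformulation of the intertwining property of $T$. With $h_L$ the Haar state, the map
$b\mapsto(\id\ot h_L\ot\id)(U_{12}^*(\id\ot\delta_L)(b)U_{12})$ is a contraction fixing $B_\xi$ pointwise. The entries of $T_{12}X^V_{13}$, for arbitrary
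linear maps $T:V\ot W_\xi\to W_\xi$, span a dense subspace of $\B(W_\xi)\ot B$. On them, our map replaces $T$ by its average over $L$, which is an
intertwiner.
\end{proof}

\section{Martin boundary of the dual of $G_q$}

By a \emph{compactification}, we mean a compact metrizable space $Z$ containing $\Lam_+$ as a dense set of isolated points, such that the identity of
$\Lam_+$ extends to a continuous map $Z\to\Lbar:z\mapsto\xi(z)$. We put $\partial Z=Z\setminus\Lam_+$ and regard $C(Z)$ as a central subalgebra of
$\ell^\infty(\cGh)$. When $z$ is given, Notation \ref{not.xi} refers to $\xi=\xi(z)$.

\begin{definition}
Let $Z$ be a compactification.
\begin{itemize}
\item $\cF(Z)\subset\ell^\infty(\cGh)$ is the \cst-algebra generated by $c_0(\cGh)$, $C(Z)$ and the entries of all $p^V_\be$.
\item $\cB(\partial Z)\subset\prod_{z\in\partial Z}B_{\xi(z)}$ is the \cst-algebra generated by $C(\partial Z)$ and the entries of all sections
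$z\mapsto\la e_{\xi(z)^\circ+\be}\ra$, where the isotypic projection is taken in $V\ot W_{\xi(z)}$.
\end{itemize}
Let $\ZM$ be the closure of $\{(\lam,\lam/(1+|\lam|))\mid \lam\in\Lam_+\}$ in $\Lbar\times\fa$. So,
$$\partial\ZM=\{(\xi,u)\mid u\text{ is a dominant unit vector and }(u,\al_i)=0\text{ whenever }\xi_i<\infty\}\;.$$
\end{definition}

We say that $\mu$ satisfies the \emph{Ney--Spitzer condition} if $\muh$ is finite on a neighbourhood of $D=\{s\in\fa\mid\muh(s)\leq1\}$. This holds if $\mu$
has finite support or, more generally, all exponential moments.

Our main result is the following.

\begin{theorem}\label{thm.main}
Let $\cG$ be monoidally equivalent to $\cK$ and let $\mu$ be a generating measure satisfying the Ney--Spitzer condition. Then $\At_\mu=\cF(\ZM)$ and there is
a $\cG$-equivariant $^*$-isomorphism
$$A_\mu\cong\cB(\partial\ZM)\;.$$
This is the section algebra of a continuous field over $\partial\ZM$ whose fibre at $(\xi,u)$ is $B_\xi$. The $\cG$-fixed point algebra is
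$C(\partial\ZM)$, and the action of $\cGh$ is given by \eqref{eq.dualaction}.
\end{theorem}

\begin{remark}
For $\cG=\SU_q(3)$, the space $\partial\ZM$ is a closed arc together with two sequences converging to its end points. Over every point of the arc, the fibre
is $C(T\backslash\SU_q(3))$. Over the term of index $n\geq 0$ of either sequence, it is induced from the adjoint action of $\operatorname{U}_q(2)$ on
$\operatorname{M}_{n+1}(\C)$. For $n=0$ this is a quantum projective plane.
\end{remark}

The proof occupies the rest of the section and has three ingredients.
\begin{itemize}
\item We show that $\cF(Z)/c_0(\cGh)\cong\cB(\partial Z)$ for every compactification $Z$.
\item We show that any strictly decreasing function on $\Lam^I_+$ generates the whole fibre $B_\xi$.
\item We compute the limits of the $r_\be$ on $\partial\ZM$ and find that they are strictly decreasing in $\be$.
\end{itemize}

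\subsection*{Asymptotics of the top components}

\begin{lemma}\label{lem.key}
Fix $\xi\in\Lbar\setminus\Lam_+$ and a representation $V$ of $\cK$. Let $E$ be the projection of $V\ot V_\lam$ onto $(V\ot V_\lam)^\tp$. As $\lam\to\xi$,
$$\|E-1\ot t_\lam\|=O(q^{n})\quad\text{where } n=\min_{j\notin I}\lam_j\;.$$
\end{lemma}
\begin{proof}
Write $E'=1\ot t_\lam$. Let $\widetilde p_\nu$ be the $\cK$-isotypic projections of $V\ot V_\lam$ and $N_\nu$ the multiplicities. The functional
$\tau=\Tr(q^{-2(\rho_I,\wt)}\,\cdot\,)$ is a trace on $\End_L(V\ot V_\lam)$ that takes values $d_I(\nu)\geq1$ on the minimal projections. Hence
$\|T\|^2\leq\tau(T^*T)$. By \eqref{eq.stable}, for $\lam$ close to $\xi$,
$$\tau(E')=\tau(E)=\sum_\nu N_\nu d_I(\nu)\;,$$
and this number does not depend on $\lam$.

Consider the $L$-intertwiner $Y=\sum_\nu q^{\ell(\nu)-\ell(\wt)}\,\widetilde p_\nu$. Every weight $\be$ of $V_\nu\ominus V_\nu^\tp$ satisfies
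$\ell(\nu)-\ell(\be)\geq2$. So $Y\leq1-(1-q^2)(1-E)$ and
$$\tau(E'Y)\leq\tau(E')-(1-q^2)\,\tau(E'(1-E))\;.$$
On the other hand, $q^{-2(\rho_I,\wt)}q^{-\ell(\wt)}=Q_V^{-1}\ot Q_{V_\lam}^{-1}$. By \eqref{eq.trace} and \eqref{eq.kappa},
\begin{align*}
\tau(E'Y)&=\sum_\nu q^{\ell(\nu)}(\tr_V\ot\tr_{V_\lam})\bigl((1\ot t_\lam)\widetilde p_\nu\bigr)=\sum_\nu q^{\ell(\nu)}N_\nu\, d(\nu)\,\kappa(\lam)\\
&=\sum_\nu N_\nu\, d_I(\nu)\,\frac{\kappa(\lam)}{\kappa(\nu)}=\tau(E')+O(q^{2n})\;.
\end{align*}
We conclude that $\|E-E'\|^2\leq\tau((E-E')^2)=2\tau(E'(1-E))=O(q^{2n})$.
\end{proof}

\begin{proposition}\label{prop.field}
Let $Z$ be a compactification and $z\in\partial Z$. There is a unique $^*$-homomorphism $\pi_z:\cF(Z)\to B_{\xi(z)}$ such that
\begin{equation}\label{eq.piz}
\lim_{\lam\to z}\|\theta_\lam(a)(v_\lam\ot1)-(v_\lam\ot1)\pi_z(a)\|=0\;.
\end{equation}
It is $\cG$-equivariant and satisfies $(\id\ot\pi_z)(p^V_\be)=\la e_{\xo+\be}\ra$ and $\|\pi_z(a)\|=\lim_{\lam\to z}\|a_\lam\|$. Consequently, the functions
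$z\mapsto\|\pi_z(a)\|$ are continuous and the $\pi_z$ yield an isomorphism $\cF(Z)/c_0(\cGh)\cong\cB(\partial Z)$.
\end{proposition}
\begin{proof}
We keep the notation of the previous proof and write $\approx$ when the difference tends to $0$ in norm. Since $\widetilde p_\nu E=e_\nu E$, Lemma
\ref{lem.key} gives
$$\widetilde p_{\lam+\be}(1\ot v_\lam)\approx e_{\lam+\be}E(1\ot v_\lam)\approx e_{\lam+\be}(1\ot v_\lam)=(1\ot v_\lam)e_{\xo+\be}\;.$$
Moreover, $(\id\ot\theta_\lam)(p^V_\be)=(X^V_{13})^*(\widetilde p_{\lam+\be})_{12}X^V_{13}$. So \eqref{eq.piz} holds for the entries of $p_\be^V$, with the
announced value of $\pi_z$. It holds trivially on $c_0(\cGh)$ and $C(Z)$. These generators form a self-adjoint set. The elements $a$ for which some
$\pi_z(a)\in B_\xi$ satisfies \eqref{eq.piz} form a closed algebra, on which $\pi_z$ is multiplicative. Finally,
$\pi_z(a)=\lim(v_\lam^*\ot1)\theta_\lam(a)(v_\lam\ot1)$, so that $\pi_z$ preserves adjoints, is equivariant and satisfies
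$\|\pi_z(a)\|\leq\liminf\|a_\lam\|$.

By \eqref{eq.orth},
$$\kappa(\lam)\,a_\lam=(\id\ot\om)\bigl((X^\lam)^*\,\theta_\lam(a)(t_\lam\ot1)\,X^\lam\bigr)\;.$$
By \eqref{eq.kappa}, $\kappa$ is bounded below by some $\kappa_0>0$. Hence $\kappa_0\limsup\|a_\lam\|\leq\|\pi_z(a)\|$. Applying this to $(a^*a)^m$ and
letting $m\to\infty$, we get $\limsup\|a_\lam\|\leq\|\pi_z(a)\|$. The last statement follows because $Z$ is compact and $\Lam_+$ is dense in it.
\end{proof}

The next result requires no moment condition. By Lemma \ref{lem.kernel}, a compactification as in its statement always exists.

\begin{proposition}\label{prop.general}
Let $\mu$ be any generating measure and $Z$ a compactification to which all $r_\be$ extend continuously. For $z\in\partial Z$, define $h_z$ on $\Lam^I_+$
by $h_z(\xo+\be)=r_\be(z)$, and define measures on $\R$ by
$$\varrho_z^V=\sum_{\nu}\mult(W_\nu^I,V\ot W_\xi)\;q^{\ell(\xo-\nu)}\frac{d_I(\nu)}{d_I(\xo)}\;\delta_{h_z(\nu)}\;.$$
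\begin{enumerate}
\item We have $\At_\mu\subset\cF(Z)$, and $\pi_z(\At_\mu)$ is generated by the entries of the $\la h_z^V\ra$.
\item If the family $(\varrho_z^V)_V$ determines $z$, then
$$\At_\mu=\{a\in\cF(Z)\mid\pi_z(a)\in\pi_z(\At_\mu)\text{ for all }z\in\partial Z\}\;.$$
\item Decompose $V\ot W_\xi$ by isometric intertwiners $s_j:W^I_{\xo+\be_j}\to V\ot W_\xi$. Identify the Hilbert spaces of $W^I_{\xo+\be_j}$ and
$W_{\xi+\be_j}$, which differ by a one-dimensional representation. If the limits $z+\be_j=\lim_{\lam\to z}(\lam+\be_j)$ exist in $Z$, then for $a\in\At_\mu$,
\begin{equation}\label{eq.dualaction}
(\id\ot\pi_z)\deh(a)=(X^V_{13})^*\Bigl(\sum_j(s_j\ot1)\,\pi_{z+\be_j}(a)\,(s_j^*\ot1)\Bigr)X^V_{13}
\end{equation}
in $\B(H_V)\ot B_\xi$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) follows from Lemma \ref{lem.kernel}, because $(\id\ot\pi_z)(k^V)=\la h_z^V\ra$.

(2) For $f\in C(\R)$, the element $(\tr_V\ot\id)(f(k^V))\in\At_\mu$ is, by \eqref{eq.trace}, the central function
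$$\lam\mapsto\sum_\be\mult(\lam+\be,V\ot\lam)\,\frac{d(\lam+\be)}{d(\lam)}\,f(r_\be(\lam))\;.$$
By \eqref{eq.stable} and \eqref{eq.kappa}, its limit at $z$ is $\int f\,d\varrho^V_z$. Since $\At_\mu$ contains $1$ and $c_0(\Lam_+)$, the Stone--Weierstrass
theorem gives $C(Z)\subset\At_\mu$. Let now $a$ belong to the right hand side and let $\eps>0$. By Proposition \ref{prop.field}, every point of $Z$ has a
neighbourhood on which $\|a_\lam-b_\lam\|<\eps$ for some $b\in\At_\mu$. A partition of unity yields an element of $\At_\mu$ at distance at most $\eps$ from $a$.

(3) By \eqref{eq.top}, there are contractive $\cK$-intertwiners $S_j:V_{\lam+\be_j}\to V\ot V_\lam$ with
$S_jv_{\lam+\be_j}=E(1\ot v_\lam)s_j\approx(1\ot v_\lam)s_j$. By the definition of $\deh$,
$$X^V_{13}\,(\id\ot\theta_\lam)(\deh(a))\,(X_{13}^V)^*\,(S_j\ot1)=(S_j\ot1)\,\theta_{\lam+\be_j}(a)\;.$$
Multiply on the right by $v_{\lam+\be_j}s_j^*\ot1$ and on the left by $1\ot v_\lam^*\ot 1$. Then apply \eqref{eq.piz} and sum over $j$.
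\end{proof}

\subsection*{Generating the fibres}

Fix $\xi\in\Lbar\setminus\Lam_+$, write $W=W_\xi$ and let $C\subset B_\xi$ be a unital \cst-subalgebra. Denote by $\cD_C$ the collection of all
$T\in\Hom_L(V\ot W,V'\ot W)$ for which the entries of $\la T\ra$ lie in $C$. It is closed under linear combinations, composition and adjoints. It contains
$S\ot1_W$ for every $\cK$-intertwiner $S$. It is also closed under $T\mapsto1_{V''}\ot T$, because $\la1\ot T\ra=1\ot\la T\ra$.

\begin{lemma}\label{lem.generate}
Let $h:\Lam_+^I\to\R$ be strictly decreasing: $h(\nu)>h(\nu')$ whenever $\nu<\nu'$. If $h^V\in\cD_C$ for all $V$, then $C=B_\xi$.
\end{lemma}
\begin{proof}
{\bf Claim.} For every $S\in\Hom_L(V,V')$, we have $S\ot1_W\in\cD_C$.

We can write $S=(1_{V'}\ot S')(t'\ot1_V)$ with $t'\in\Hom_\cK(\C,V'\ot\overline{V'})$ and $S'\in\Hom_L(\overline{V'}\ot V,\C)$. So we may assume that $V'=\C$.

Take $\eta=n\sum_{j\notin I}\om_j$. Then $V_\eta^\tp$ is spanned by a unit vector $v$. For $n$ large, Lemma \ref{lem.key} shows that $E$ maps
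$V\ot\C v$ bijectively onto $(V\ot V_\eta)^\tp$. By \eqref{eq.top}, there is then a $T\in\Hom_\cK(V\ot V_\eta,V_\eta)$ with
$$S=v^*TE(1\ot v)=v^*T(1\ot v)\;.$$
Let $\overline e$ be the projection onto the lowest weight line $\C\overline v$ of $\overline V_\eta$, which is $L$-invariant. In $\overline V_\eta\ot W$, the
component $\overline v\ot W$ has highest weight $\xo-\eta$, and all other components have strictly larger highest weights. So $\overline e\ot1_W$ is a spectral
projection of $h^{\overline V_\eta}$ and belongs to $\cD_C$. Take $0\neq t\in\Hom_\cK(\C,V_\eta\ot\overline V_\eta)$. Then
$(1\ot\overline e)t=c\,v\ot\overline v$ with $c\neq0$, and
$$t^*(1\ot\overline e)(T\ot1)(1_V\ot t)=|c|^2S\;.$$
After tensoring with $1_W$, every factor on the left lies in $\cD_C$. This proves the claim.

Every representation of $L$ embeds in the restriction of a representation of $\cK$. By the claim, membership of $\cD_C$ therefore makes sense when $V,V'$ are
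merely representations of $L$, independently of the embeddings. The same stability properties hold, and still $h^V\in\cD_C$.

Let $R:\C\to\overline W\ot W$ and $\overline R:\C\to W\ot\overline W$ solve the conjugate equations for $L$. The trivial representation occurs once in
$\overline W\ot W$ and all other components have highest weight $\nu>0$. Hence $RR^*$ is a multiple of a spectral projection of $h^{\overline W}$ and belongs to
$\cD_C$. For arbitrary $T\in\Hom_L(V\ot W,W)$, put $T^\flat=(T\ot1_{\overline W})(1_V\ot\overline R)$. The conjugate equations give
$$T=(\overline R^*\ot1_W)(1_W\ot RR^*)(T^\flat\ot1_W)\in\cD_C\;.$$
By Lemma \ref{lem.span}, $C=B_\xi$.
\end{proof}

\subsection*{The Green function up to the walls}

Assume that $\mu$ satisfies the Ney--Spitzer condition. Then $D$ is compact, convex and $\cW$-invariant. Near $D$, the function $\muh$ is smooth with positive
definite Hessian. Since $\muh(0)<1$, every unit vector $u$ is the outer normal at a unique point $s_u\in\partial D$, and $u\mapsto s_u$ is a $\cW$-equivariant
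diffeomorphism. The support function $\|x\|_D=\max_{s\in D}(s,x)$ has gradient $s_{x/|x|}$. For a root $\al$, the function $(\nabla\muh,\al)$ vanishes on
$\al^\perp$. Integrating the Hessian along the segment from $s_u$ to its projection on $\al^\perp$, we find a continuous function $b_\al>0$ such that
\begin{equation}\label{eq.signs}
(s_u,\al)=b_\al(u)\,(u,\al)\;.
\end{equation}

We use the following form of the stationary phase formula \cite[Theorems 7.7.1 and 7.7.5]{Ho}. Let $f_u,a_u$ be smooth functions near a compact set
$K\subset\R^n$, depending smoothly on a parameter $u$ in a compact manifold, with $\operatorname{Re}f_u\leq0$ and $a_u$ supported in $K$. Assume that
$\operatorname{Re}f_u$ and $df_u$ vanish simultaneously at a single point $y_u \in K$, which depends smoothly on $u$, and that $f_u(y_u)=0$ and $f_u''(y_u)$ is
invertible. Then $R^{n/2}\int a_ue^{Rf_u}$ has a complete asymptotic expansion in powers of $1/R$, uniformly in $u$. The coefficients are smooth in $u$ and the
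leading one is $(2\pi)^{n/2}\det(-f_u''(y_u))^{-1/2}a_u(y_u)$.

\begin{proposition}\label{prop.green}
Put $m(\lam)=\gamma(\lam)/d(\lam)$ and write $\lam+\rho=Ru$ with $|u|=1$. There is a continuous function $k>0$ on the unit sphere such that, uniformly in
$\lam\in\Lam_+$,
$$m(\lam)=\bigl(k(u)+O(1/R)\bigr)\;R^{-\frac{r-1}{2}-|R_+|}\;\dim V_\lam\;e^{-\|\lam+\rho\|_D}\;.$$
\end{proposition}
\begin{proof}
Let $J(s)=\prod_{\al\in R_+}2\sinh((\al,s)/2)$ be the Weyl denominator. For $x\in\Lam$, let $M(x)$ and $M_t(x)$ be the coefficients of $e^{(s,x)}$ in
$J/(1-\muh)$ and in $Je^{t(\muh-1)}$. Then $M$ is $\cW$-antisymmetric, $M=\int_0^\infty M_t\,dt$, and $m(\lam)=M(\lam+\rho)$ by Weyl's character formula.

Write $x=Ru$. For $s$ in a small compact neighbourhood of $D$, we have $|M_t(x)|\leq Ce^{t(\muh(s)-1)-(s,x)}$. Use this with $s=s_u+\eps u$ for
$t\leq\tau_0R$ and with $s=0$ for $t\geq\tau_1R$. If $\tau_0$ is small and $\tau_1$ is large, these two ranges contribute $O(e^{-\eps'R})$ to
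$e^{\|x\|_D}M(x)$, for some $\eps'>0$. We may assume that all $\tau_u:=|\nabla\muh(s_u)|^{-1}$ lie in $]\tau_0,\tau_1[$. Take $\zeta\in C_c^\infty(]0,\infty[)$
equal to $1$ on $[\tau_0,\tau_1]$. Fourier inversion on the torus dual to $\Lam$ gives
\begin{gather*}
e^{\|x\|_D}M(x)=R\iint\zeta(\tau)\,J(s_u+i\vartheta)\,e^{Rf_u(\tau,\vartheta)}\,d\vartheta\,d\tau+O(e^{-\eps'R})\;,\\
f_u(\tau,\vartheta)=\tau\bigl(\muh(s_u+i\vartheta)-1\bigr)-i(u,\vartheta)\;.
\end{gather*}
The support of $(c_\be)$ generates $\Lam$, so $\operatorname{Re}f_u<0$ unless $\vartheta=0$ in the torus. Up to an exponentially small error, we may thus cut off
to a neighbourhood of $\vartheta=0$. On $\vartheta=0$, the only critical point is $\tau=\tau_u$. There, with $A=\tau_u\,\muh''(s_u)$,
$$\det(-f_u'')=\det(A)\;\bigl(\nabla\muh(s_u),A^{-1}\nabla\muh(s_u)\bigr)>0\;.$$
By stationary phase, with $N=|R_+|$,
\begin{equation}\label{eq.expansion}
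R^{\frac{r-1}2}\,e^{\|x\|_D}M(x)=\sum_{j=0}^{N}a_j(u)R^{-j}+O(R^{-N-1})\;.
\end{equation}
The $a_j$ are smooth, and $a_0(u)=k_0(u)J(s_u)$ with $k_0$ positive and $\cW$-invariant.

The left hand side of \eqref{eq.expansion} is antisymmetric. Antisymmetrizing, which does not change $a_0$, we may assume that all $a_j$ are antisymmetric. They
then vanish on every root hyperplane, so that they are smooth multiples of $\varpi(u)=\prod_{\al\in R_+}(u,\al)$. By \eqref{eq.signs}, $a_0/\varpi$ is strictly
positive. For $x=\lam+\rho$, Weyl's dimension formula gives $\varpi(u)=\varpi(\rho)R^{-N}\dim V_\lam\geq\varpi(\rho)R^{-N}$. Hence the terms with $j\geq1$ and the
remainder in \eqref{eq.expansion} are all $O(\varpi(u)/R)$.
\end{proof}

\begin{lemma}\label{lem.limits}
Every $r_\be$ extends continuously to $\ZM$. For $z=(\xi,u)\in\partial\ZM$, the function $h_z$ is strictly decreasing, and for $\nu\in\Lam_+^I$,
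\begin{equation}\label{eq.hz}
h_z(\nu)\;q^{\ell(\xo-\nu)}\frac{d_I(\nu)}{d_I(\xo)}=e^{-(s_u,\nu-\xo)}\prod_{\al\in R_+^I}\frac{(\nu+\rho,\al)}{(\xo+\rho,\al)}\;.
\end{equation}
\end{lemma}
\begin{proof}
Let $\nu=\xo+\be$. If $\nu\notin\Lam_+^I$, then $r_\be$ vanishes near $z$. Otherwise, by Proposition \ref{prop.green}, $m(\lam+\be)/m(\lam)$ tends to the right
hand side of \eqref{eq.hz} as $\lam\to z$. By \eqref{eq.kappa}, $d(\lam+\be)/d(\lam)$ tends to the factor next to $h_z(\nu)$. Since $g=m/d$, this proves the
continuity and \eqref{eq.hz}.

Up to an additive constant, $-\log h_z$ is the restriction of the function
$$\nu\mapsto(s_u,\nu)+\hbar\,\ell(\nu)+\sum_{\al\in R_+^I}\log\frac{\sinh\hbar(\nu+\rho,\al)}{(\nu+\rho,\al)}$$
on the convex cone spanned by $\Lam_+^I$. Its gradient is $s_u+\hbar\sum_{\al\in R_+}y_\al\al$. Here $y_\al=1$ for $\al\notin R_+^I$, while for $\al \in R_+^I$ it is
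the value at $t=\hbar(\nu+\rho,\al)$ of $\coth t-1/t$, a function increasing from $0$ to $1$.

We check that this gradient has a positive scalar product with every $\al_i$. By \eqref{eq.signs}, $(s_u,\al_i)\geq0$, and the term $\al=\al_i$ is strictly
positive. The other positive roots that are not orthogonal to $\al_i$ come in pairs $\al,\al'$, exchanged by the reflection in $\al_i$, with $(\al,\al_i)>0$. It
suffices to see that $y_\al\geq y_{\al'}$. This is clear if $\al\notin R_+^I$. If $\al\in R_+^I$, then $(\al,\al_i)>0$ forces $i\in I$. So $\al'\in R_+^I$ and
$(\nu+\rho,\al')<(\nu+\rho,\al)$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.main}}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Lemma \ref{lem.limits}, Proposition \ref{prop.general} applies to $\ZM$. By Lemma \ref{lem.generate}, $\pi_z(\At_\mu)=B_\xi$ for every $z=(\xi,u)$.

It remains to check that the measures $\varrho_z^V$ determine $z$. Let $\eta\in\Lam_+$. In $V_\eta\ot W_\xi$, the highest weight $\xo+\eta$ occurs once and all
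others are strictly smaller. So the smallest atom of $\varrho_z^{V_\eta}$ lies at $h_z(\xo+\eta)$. By \eqref{eq.hz}, the product of its position and its mass is
$$e^{-(s_u,\eta)}\prod_{\al\in R_+^I}\frac{(\eta+\xo+\rho,\al)}{(\xo+\rho,\al)}\;.$$
The exponential growth rate of this function of $\eta$ determines $s_u$, and hence $u$. The polynomial is then determined as well. Its linear factors involving a
single coordinate are the $\eta_i+\xi_i+1$ with $i\in I$, and these determine $\xi$.

So $\At_\mu=\cF(\ZM)$, and the description of $A_\mu$ follows from Proposition \ref{prop.field}. The action on each fibre being ergodic, the fixed sections are the
scalar ones. Formula \eqref{eq.dualaction} applies with $(\xi,u)+\be=(\xi+\be,u)$.
\end{proof}

\section{Martin boundary of the dual of $A_o(F)$}

Let $\cG=A_o(F)$ with $F\overline F=\pm1$ and $\Tr(F^*F)>2$. For $F$ of size at least $2$, this only excludes $\SU_{\pm1}(2)$. By \cite[Theorem 5.3]{BDRV}, $\cG$ is
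monoidally equivalent to $\cK=\SU_{\mp q}(2)$, where $q+q^{-1}=\Tr(F^*F)$. Now $\Lam=\Z$, and $B_\infty=S^1\backslash B$ is the higher dimensional Podle\'s sphere
of \cite{VVV}. Consider the equivariant map
$$\Phi:S^1\backslash B\to\ell^\infty(\cGh)/c_0(\cGh):b\mapsto\bigl((\id\ot\om)((X^x)^*(1\ot b)X^x)\bigr)_{x\in\N}\;.$$
Theorem 6.1 in \cite{VVV} says that $\Phi$ is a $^*$-isomorphism onto $A_\mu$, intertwining the actions of $\cG$ and $\cGh$, if $\mu$ is generating and
$\sum_xx\mu(x)<\infty$.

For an arbitrary generating $\mu$, let $Y_\mu$ be the compact space of all pointwise limits $h:\Z\to\,]0,\infty[$ of functions $k\mapsto g(y_n+k)/g(y_n)$ with
$y_n\to\infty$. Denote by $\mathbf 1$ the constant function $1$ on $\Z$.

\begin{theorem}\label{thm.rankone}
Let $\mu$ be any generating measure on $\Irred(A_o(F))=\N$.
\begin{enumerate}
\item There is a $\cG$-equivariant $^*$-isomorphism
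$$A_\mu\cong\{f\in C(Y_\mu,S^1\backslash B)\mid f(\mathbf 1)\in\C1\text{ in case }\mathbf 1\in Y_\mu\}\;.$$
The action of $\cGh$ is given by \eqref{eq.dualaction}, the translate of $h$ by $k$ being $h(\,\cdot+k)/h(k)$.
\item The following are equivalent: $\Phi$ is a $^*$-isomorphism onto $A_\mu$; the action of $\cG$ on $A_\mu$ is ergodic; $\gamma(y+1)/\gamma(y)\to1$ as $y\to\infty$.
\item These equivalent conditions hold whenever $\displaystyle\sum_{x\in\N}\frac{x}{\log(x+2)}\,\mu(x)<\infty$.
\end{enumerate}
\end{theorem}

Far from the origin, the central random walk looks like the walk on $\Z$ with step distribution $\sigma(k)=c_kq^{-k}$. This distribution is the $\mu$-average over $x$
of probability measures on $\{-x,-x+2,\ldots,x\}$. As $\mu$ charges some odd number, $\sigma(\pm1)>0$.

\begin{lemma}\label{lem.ratio}
Under the moment condition in Theorem \ref{thm.rankone}(3), we have $\gamma(y+1)/\gamma(y)\to1$.
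\end{lemma}
\begin{proof}
Put $U=\sum_n\sigma^{*n}$. The numbers $q^kU(k)$ are the coefficients of $1/(1-\muh)$. Therefore
$$U(-k)=q^{2k}U(k)\quad\text{and}\quad\gamma(y)=d(y)q^y\,\bigl(U(y)-q^2U(y+2)\bigr)\;.$$
Since $d(y)q^y\to(1-q^2)^{-1}$, it suffices to prove that $U(y-1)/U(y)\to1$. Write $a=\sigma(1)$. By dominated convergence,
$$M(y):=\sum_k\min(|k|,y)\,\sigma(k)\leq\sum_x\min(x,y)\,\mu(x)=o(\log y)\;.$$

{\bf A lower bound.} As $U\leq U(0)$, the expected time $U_-=\sum_{k\geq0}U(-k)$ spent in $-\N$ is finite. So the law $\sigma_+$ of the first strictly positive value of
the walk is a probability measure. We have $\sigma_+(1)\geq a$, and the tails $T_k=\sigma_+(]k,\infty[)$ satisfy $T_k\leq U_-\,\sigma(]k,\infty[)$. Let
$U_+(y)\leq U(y)$ be the probability that $y$ is a strict ladder height. Then $U_+(0)=1$ and $U_+(y)=\sum_{k=1}^y\sigma_+(k)U_+(y-k)$. The sequence
$\phi(y)=\prod_{k=1}^y(1+T_k/a)^{-1}$ is non-increasing, whence
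$$\sum_{k=1}^y\sigma_+(k)\phi(y-k)\geq(1-T_y)\phi(y)+a\bigl(\phi(y-1)-\phi(y)\bigr)=\phi(y)\;.$$
By induction, $U_+\geq\phi$. So,
\begin{equation}\label{eq.lower}
U(y)\geq\exp\bigl(-U_-M(y)/a\bigr)=y^{-o(1)}\;.
\end{equation}

{\bf The difference $U(y-1)-U(y)$.} Let $S_t$ be the walk in continuous time with jump rate $1$, so that $U(y)=\int_0^\infty\mathbb P(S_t=y)\,dt$. The number $N_t$ of
steps equal to $+1$ is Poisson with mean $at$ and is independent of $S_t-N_t$. Hence,
$$\mathbb P(S_t=y-1)=\mathbb E\Bigl[\frac{N_t}{at}\,;\,S_t=y\Bigr]\;.$$
Fix $\eps>0$. By the inequalities of Cauchy--Schwarz and Chernoff, there are $C,b>0$ such that
$$|\mathbb P(S_t=y-1)-\mathbb P(S_t=y)|\leq\eps\,\mathbb P(S_t=y)+Ce^{-bt}\quad\text{for all } t\geq1 \text{ and all } y\;.$$
We use this for $t\geq b^{-1}\log y$. For smaller $t$, we bound the left hand side by $\mathbb P(S_t\geq y-1)\leq tM(y)/(y-1)$. Integrating,
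$$|U(y-1)-U(y)|\leq\eps\,U(y)+O\bigl((\log y)^3/y\bigr)\;.$$
By \eqref{eq.lower}, the last term is $o(U(y))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rankone}]
(1) Let $Z=\N\cup Y_\mu$ be the smallest compactification to which all $r_k$ extend. On $\partial Z=Y_\mu$ we have $\xi=\infty$, so the sections $\la e_k\ra$ are
constant. Their entries generate $S^1\backslash B$ by Lemma \ref{lem.generate}. Hence $\cB(\partial Z)=C(Y_\mu,S^1\backslash B)$. For $h\in Y_\mu$ and $n\geq1$,
$$\varrho_h^{V_n}-\varrho_h^{V_{n-2}}=q^{-n}\delta_{h(n)}+q^n\delta_{h(-n)}\;,$$
where $V_{-1}=0$. As $q^n\neq q^{-n}$, this measure determines both $h(n)$ and $h(-n)$. So Proposition \ref{prop.general}(2) applies, and it remains to compute
$C=\pi_h(\At_\mu)$. Clearly $C=\C1$ if $h=\mathbf 1$. We show that $C=S^1\backslash B$ otherwise.

Let $\cS$ be the set of functions $f$ on $\Z$ with $f^V\in\cD_C$ for all $V$. It is a unital $^*$-algebra that contains $h$ and is closed under pointwise limits. So it
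consists of all functions that are constant on the classes $[k]$ of some equivalence relation $\sim$. By \eqref{eq.partial}, $\cD_C$ is stable under
$\tr_{V_1}\ot\id$. Applying this map to $f^{V_1\ot V}$, we see that $\cS$ is stable under $f\mapsto q^{-1}f(\,\cdot+1)+qf(\,\cdot-1)$. Thus $k\sim k'$ implies
$$q^{-1}\delta_{[k+1]}+q\,\delta_{[k-1]}=q^{-1}\delta_{[k'+1]}+q\,\delta_{[k'-1]}\;,$$
and therefore $k\pm1\sim k'\pm1$.

If $\sim$ is not the equality relation, it follows that $h$ is periodic. From $P_\mu(g)\leq g$ and Fatou's lemma, we get $\sum_k\sigma(k)h(j+k)\leq h(j)$ for all $j$. A
periodic $h$ attains its minimum and is then constant, because $\sigma(\pm1)>0$. So for $h\neq\mathbf 1$, the algebra $\cS$ contains all functions, and Lemma
\ref{lem.generate} gives $C=S^1\backslash B$.

(2) and (3). If $\Phi$ is an isomorphism onto $A_\mu$, the action is ergodic. If the action is ergodic, $Y_\mu$ is a single point by (1), so that
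$\gamma(y+1)/\gamma(y)$ converges. The limit is $1$, because $\gamma$ is bounded and not summable. If the ratio tends to $1$, then $Y_\mu$ consists of the function
$k\mapsto q^{2k}$, and the proof of (1) gives $\At_\mu=\cF(\N\cup\{\infty\})$. By Lemma \ref{lem.ratio}, this applies in particular to $\delta_1$. So
$A_\mu=A_{\delta_1}$, and $\Phi$ is an isomorphism onto this algebra by \cite[Theorem 6.1]{VVV}. Finally, (3) is Lemma \ref{lem.ratio}.
\end{proof}

\section{Optimality of the moment conditions}

We return to an arbitrary $\cG$ monoidally equivalent to $\cK$.

\begin{theorem}\label{thm.sharp}
Let $w:\Lam_+\to[0,\infty[$. Assume that either
\begin{itemize}
\item $r=1$ and $\liminf_{x\to\infty}w(x)\log(x)/x=0$, or
\item $r\geq2$ and $\log(1+w(\lam))=o(|\lam|)$.
\end{itemize}
Then there is a generating measure $\mu$ with $\sum_\lam w(\lam)\mu(\lam)<\infty$ and $\At_\mu\not\subset\cF(\ZM)$. For $\cG=A_o(F)$, the action of $\cG$ on $A_\mu$ is
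not ergodic, so that $A_\mu$ is not equivariantly isomorphic to $S^1\backslash B$.
\end{theorem}
\begin{proof}
Put $\eta=\om_1$ and let $\mu_0$ be the uniform measure on the fundamental weights. Starting from $N_0=1$ and $\eps_0=1/2$, we choose integers $N_j>N_{j-1}$ and numbers
$\eps_j>0$ with
\begin{equation}\label{eq.small}
\eps_j\bigl(1+w(N_j\eta)\bigr)\leq\eps_{j-1}/2\;.
\end{equation}
Then $\mu=(1-\sum_{j\geq1}\eps_j)\mu_0+\sum_{j\geq1}\eps_j\delta_{N_j\eta}$ is generating and has a finite $w$-moment. Put
$\mu_j''=\sum_{i\geq j}\eps_i\delta_{N_i\eta}$, $\mu_j'=\mu-\mu_j''$ and $\gamma_j=\sum_n(\mu_j')^{*n}$. We arrange that
\begin{equation}\label{eq.trunc}
\gamma_j(n\eta)\leq\eps_j/j\quad\text{for all } n\geq N_j/2\;.
\end{equation}

If $r=1$, take $\eps_j=6N_{j-1}\log(N_j)/N_j$. By assumption, \eqref{eq.small} holds for suitable large $N_j$. The measure $\mu_j'$ is supported in $[0,N_{j-1}]$ and has
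mass at most $1-\eps_j$. It needs at least $N_j/(2N_{j-1})$ steps to reach $n\geq N_j/2$. Since $\eps_j\geq1/N_j$,
$$\gamma_j(n)\leq\eps_j^{-1}\exp\Bigl(-\frac{\eps_jN_j}{2N_{j-1}}\Bigr)=\eps_j^{-1}N_j^{-3}\leq\eps_j/N_j\leq \eps_j/j\;.$$

If $r\geq2$, the measure $\mu_j'$ is dominated by the finitely supported generating probability measure
$(1-\sum_{1\leq i<j}\eps_i)\mu_0+\sum_{1\leq i<j}\eps_i\delta_{N_i\eta}$, which only depends on earlier choices. Let $D$ be its convex body. By \eqref{eq.signs}, the
unique point of $D$ maximizing $(\,\cdot\,,\eta)$ is orthogonal to $\al_2$, and so differs from $2\hbar\rho\in D$. Hence $\|\eta\|_D>2\hbar(\rho,\eta)$. Proposition
\ref{prop.green} then bounds $\gamma_j(n\eta)$ by an exponentially decreasing sequence that only depends on earlier choices. Define $\eps_j$ by equality in
\eqref{eq.small}. As $w$ is subexponential, \eqref{eq.trunc} holds for $N_j$ large.

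In both cases, $\mu^{*n}\leq(\mu_j')^{*n}+n\,\mu_j''*\mu^{*(n-1)}$, and $\mu_j''$ has mass at most $2\eps_j$. The sequence $d(n\eta)q^{2n(\rho,\eta)}$ is increasing by
\eqref{eq.kappa}. For fixed $l$ and large $j$, \eqref{eq.apriori} and \eqref{eq.trunc} give
$$\gamma((N_j-l)\eta)\leq\eps_j\Bigl(\frac1j+\frac{2q^{2l(\rho,\eta)}}{(1-\muh(0))^2}\Bigr)\;,\quad\text{while}\quad\gamma(N_j\eta)\geq\eps_j\;.$$
For $l$ large, we get $\gamma(N_j\eta)\geq2\gamma((N_j-l)\eta)$ for all large $j$. So $\gamma((n+1)\eta)/\gamma(n\eta)$ does not converge: its limit would exceed $1$,
whereas $\gamma$ is bounded. For $A_o(F)$, Theorem \ref{thm.rankone}(2) shows that the action is not ergodic.

If we had $\At_\mu\subset\cF(\ZM)$, the central function
$$(\tr_{V_\eta}\ot\id)\bigl(p_\eta^{V_\eta}k^{V_\eta}\bigr):\lam\mapsto\frac{\gamma(\lam+\eta)}{\gamma(\lam)}\,\frac{d(\lam)}{d(\lam+\eta)}$$
would belong to $\cF(\ZM)$. By Proposition \ref{prop.field}, it would converge along the sequence $n\eta$, which converges in $\ZM$. This is impossible, since
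$d(n\eta)/d((n+1)\eta)$ has a non-zero limit.
\end{proof}

\end{document}
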